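# The free energy of the rotating Bose gas: Feynman's vortex law in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interacting Bose gas in dimension $d\in\{2,3\}$ at positive temperature when it rotates with angular velocity $B$ or, equivalently, is placed in a constant magnetic field $B$. Onsager and Feynman predicted that a superfluid responds by forming quantised vortices. Their free energy per unit volume is of order $|B|\log(1/|B|)$, whereas the response of a normal fluid is of order $B^2$.

We prove this law, with upper and lower bounds of the same order in $B$, uniformly in the volume. The result covers every continuous, repulsive, superstable pair potential of finite range, at small but fixed coupling and above an explicit threshold for the chemical potential. In $d=2$ the threshold agrees to leading order with the predicted Berezinskii–Kosterlitz–Thouless point. It follows that the limiting free energy is singular at $B=0$, and that the gas shows the Meissner effect in the sense of Schafroth. The proof extracts an integer-valued current from the Brownian loops and estimates its characteristic function by a multi-scale resampling procedure.

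*MSC 2020.* 82B10; 82B26; 82D50; 60J65; 60K35.

*Keywords and phrases.* Interacting Bose gas, free energy, thermodynamic limit, Brownian loop soup, superfluidity, quantised vortices, Meissner effect.

## 1. Introduction

### 1.1. Background, ansatz and purpose

Feynman [Fe53] proposed to understand the low-temperature phase of the Bose gas through the Brownian loops in its partition function. König [K26], continuing [ACK11], recently turned this picture into a variational formula for the free energy at all densities. He conjectures that the free energy is singular at a critical density if $d\ge3$, and he notes that condensation is too fine a property to be read off from it. Condensation has since been proved for dilute hard spheres [OAI26]. This leaves the thermodynamic question: does the free energy of the interacting gas reveal its superfluid phase?

We show that it does once the gas is set into slow rotation. According to Onsager [On49] and Feynman [Fe55], a superfluid rotates by forming $|B|/2\pi$ vortices per unit area, each with a logarithmically large kinetic energy. The predicted cost per unit volume is
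$$\tfrac12\rho_{\rm s}\,|B|\log(1/|B|),\qquad B\to0,\tag{1.1}$$
where $\rho_{\rm s}$ is the superfluid density. We derive this order of magnitude from the many-body Hamiltonian. The volume tends to infinity first, at fixed interaction and temperature, and $B$ tends to zero afterwards.

### 1.2. The rotating Bose gas

Let $d\in\{2,3\}$ and $\Lambda=(\mathbb R/L\mathbb Z)^d$. The inverse temperature $\beta\in(0,\infty)$ is fixed throughout.

**Assumption (V).** *The function $v\colon\mathbb R^d\to[0,\infty)$ is even and continuous, has compact support, and satisfies $v(0)>0$ and $\int v=1$.*

Up to normalisation this is the class considered in [K26]; the condition $v(0)>0$ amounts to superstability.

For $BL^2\in2\pi\mathbb Z$, let $\nabla_B$ be a covariant derivative with curvature $B\,dx_1\wedge dx_2$ on a line bundle over $\Lambda$. This means magnetic-periodic boundary conditions. We take $\nabla_0=\nabla$. With a coupling constant $\lambda>0$, put
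$$H_N^B=-\sum_{i=1}^N\nabla_{B,i}^2+\lambda\sum_{i<j}v(x_i-x_j).$$
This is also the Hamiltonian in a frame rotating with angular velocity $B$, with the centrifugal force compensated. The partition function and the pressure are
$$Z_L(\mu,B)=\sum_{N\ge0}e^{\beta\mu N}\,{\rm Tr}_+e^{-\beta H^B_N},\qquad p_L(\mu,B)=\frac1{\beta L^d}\log Z_L(\mu,B),$$
where ${\rm Tr}_+$ is the trace over symmetric wave functions. We write $\rho_L(\mu)=\partial_\mu p_L(\mu,0)$ for the density at rest.

### 1.3. Rewrite in terms of the Brownian loop soup

Let $W^t_{x,y}$ be the unnormalised Brownian bridge measure on $\Lambda$ with generator $\Delta$ and duration $t$. The loop measure is
$$\nu=\sum_{j\ge1}\frac{e^{\beta\mu j}}j\int_\Lambda dx\,W^{j\beta}_{x,x}.$$
A loop consists of *legs* of duration $\beta$, whose starting points are the *particles*. Two legs $f,f'$ have the energy $\lambda\int_0^\beta v(f(t)-f'(t))\,dt$. For families $\omega,\omega'$ of legs, $\Phi(\omega)$ is the energy within $\omega$, and $\Phi(\omega,\omega')$ is their mutual energy.

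Let $\mathbb P$ be the probability measure on loop configurations proportional to $e^{-\Phi}\sum_r\nu^{\otimes r}/r!$. The Feynman–Kac representation [G70], with Itô's formula for the magnetic term, gives
$$\frac{Z_L(\mu,B)}{Z_L(\mu,0)}=\mathbb E[{\rm Hol}].\tag{1.2}$$
Here ${\rm Hol}$ is the product of the holonomies of all loops. The holonomy of a contractible loop is $e^{iBa}$, where $a$ is the signed area enclosed by its projection onto the $(x_1,x_2)$-plane. In particular, $p_L(\mu,B)\le p_L(\mu,0)$.

The results are stated in Section 2 and discussed in Section 3. Sections 4–6 contain the three steps of the lower bound, and Section 7 completes all proofs.

## 2. Main results

For $\lambda<1$ put
$$\rho_*=\frac{\log(1/\lambda)}{4\pi\beta}\quad\text{if }d=2,\qquad\rho_*=\frac{\zeta(3/2)}{(4\pi\beta)^{3/2}}\quad\text{if }d=3.$$

**Theorem 2.1 (The cost of rotation).** *Suppose that Assumption (V) holds, and fix $\varepsilon\in(0,1]$. There are $\lambda_0,c>0$, depending only on $d,\beta,v,\varepsilon$, with the following property. Let $\lambda\le\lambda_0$ and*
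$$(2+\varepsilon)\lambda\rho_*\le\mu\le1/\beta.\tag{2.1}$$
*Then there is $B_0>0$ such that, for $0<|B|\le B_0$ and all sufficiently large $L$ with $BL^2\in2\pi\mathbb Z$,*
$$p_L(\mu,0)-p_L(\mu,B)\ \ge\ c\,\mu^{(d-2)/2}\,|B|\log(1/|B|).$$

This order in $B$ is exact, and the matching bound needs no smallness of $\lambda$.

**Theorem 2.2 (Upper bound).** *Suppose that Assumption (V) holds. There is $C=C(d,\beta)$ such that, for all $\lambda>0$, $\mu\in\mathbb R$, $0<|B|\le\frac12$ and $L\in\sqrt{2\pi/|B|}\,\mathbb N$,*
$$p_L(\mu,0)-p_L(\mu,B)\le\tfrac12\rho_L(\mu)|B|\log(1/|B|)+C(1+|\mu|)(1+\rho_L(\mu))|B|.$$

Let $p(\mu,B)=\limsup_Lp_L(\mu,B)$. Let ${\rm f}(\rho,B)$ be the lower limit of $-(\beta L^d)^{-1}\log{\rm Tr}_+e^{-\beta H_N^B}$ with $N=\lfloor\rho L^d\rfloor$. For $B=0$ both are limits, and they are Legendre transforms of each other [Ru69]. The function ${\rm f}(\rho,0)$ is the free energy studied in [K26].

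**Corollary 2.3 (Singularity of the free energy).** *There are $C,\lambda_0>0$ such that, whenever $\lambda\le\lambda_0$ and $C\rho_*\le\rho\le1/(2\beta\lambda)$,*
$$\liminf_{B\to0}\frac{{\rm f}(\rho,B)-{\rm f}(\rho,0)}{|B|\log(1/|B|)}>0.$$
*In particular, ${\rm f}(\rho,\cdot)$ has infinite one-sided derivatives at $B=0$.*

Following Schafroth [Sc55], regard the particles as charged and let a uniform induction $B$ adjust itself to an applied field $H$.

**Corollary 2.4 (Meissner effect).** *In the situation of Theorem 2.1 there is $H_0>0$ such that, for $|H|\le H_0$, the function $B\mapsto p(\mu,B)-\frac12(B-H)^2$ has its unique maximum at $B=0$.*

**Remark 2.5 (Other regimes).** At small fugacity, the Mayer expansion of the loop gas [G70] converges absolutely also with the phases in (1.2), and it gives a response of order $B^2$. For the condensed ideal gas in $d=3$, the response at fixed density is of order $|B|$ [Sc55]. The logarithm is thus an effect of the interaction. We use neither fact. ◊

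**Remark 2.6 (Two dimensions).** In $d=2$ there is no condensate at positive temperature, and [K26] conjectures that there are no interlacements either. The singularity nevertheless occurs. The value $2\lambda\rho_*=\lambda\log(1/\lambda)/(2\pi\beta)$ is the leading term of the predicted critical chemical potential [PRS01]. ◊

**Remark 2.7 (What is not proved).** The coefficient in Theorem 2.1 is smaller than the one predicted in (1.1), and the coupling has to be weak. The singularity is in $B$. We do not settle the conjectures of [K26] about the dependence on $\rho$ at $B=0$. ◊

## 3. Discussion

### 3.1. Our strategy

By (1.2), we must show that an oscillating expectation is as small as $\exp(-cL^d|B|\log(1/|B|))$. An error $e^{\delta L^d}$ with fixed $\delta>0$ would be fatal. Every step therefore has to be an exact resampling of $\mathbb P$, or has to cost only $e^{O(B^2L^d)}$.

In Section 4 we show that, outside a sparse set, every cell of side length of order $\mu^{-1/2}$ contains many pieces of long loops.

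In Section 5 we erase some of these pieces and reconnect them. After suitable conditioning, the reconnections form an integer-valued current with prescribed divergence and binomial weights.

In Section 6 we treat this current. It is the gradient of an integer-valued height function, and we replace the heights by real ones. Integrality then survives only on a sparse set of *charged* faces, which we thin out scale by scale. If a box of area $|B|^{-1}\log(1/|B|)$ contains few charged faces, the phase can be averaged to zero in about $\log^2(1/|B|)$ disjoint ways. If it contains many, it is correspondingly improbable. The charged faces play the role of vortex cores.

### 3.2. Literature survey

Vortices have been derived from many-body theory in the Gross–Pitaevskii limit, in which the interaction shrinks as the particle number grows [LS06]. The logarithmic energy of vortices is well understood for the limiting functionals [SS07, CY08]. Superfluidity is proved in the same limit in [LSY02]. These results do not allow the volume to grow at fixed coupling.

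Free energy expansions in the thermodynamic limit, such as [BOS26], have an error at fixed density and therefore cannot resolve (1.1). The preprint [Sü24] argues that infinite cycles come with a singularity at $B=0$. We know of no earlier proof of a lower bound of order (1.1) for an interacting continuum gas in the thermodynamic limit.

The closest work in method is [OAI26]. It also bounds the probability that prescribed cells are simultaneously defective, and it also reroutes Brownian bridges. A trace estimate like our Lemma 4.2, based on exterior powers, appears there too. Its long-distance step is a second-moment argument for a positive quantity, whereas we need cancellations.

Removing charges scale by scale through convex decompositions is the idea of Fröhlich and Spencer [FS81]. Section 6 gives a probabilistic version that needs neither analytic weights nor correlation inequalities; compare [DEG26] for disordered height functions. We also use auxiliary variables in the manner of [ES88], equilibrium inequalities of the type in [FV77], witness trees as in [DRS12], and localisation in Fock space [Le11].

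## 4. Local estimates for the gas at rest

In Sections 4 and 5 we assume (2.1), with $\lambda$ small and $L$ large. Constants $c,C$ depend only on $d,\beta,v,\varepsilon$ unless indicated otherwise.

Let $A$ be a large constant, fixed in the proof of Lemma 4.3. Divide $\Lambda$ into cubic *cells* of side $\ell$, where $A\le\mu\ell^2\le4A$. We identify a cell with its centre. Put
$$\varrho=\mu/\lambda,\qquad k=\lceil1/(\beta\mu)\rceil,\qquad\tau=k\beta,\qquad n=\varrho\,\ell^{d-2}.$$
Then (2.1) implies
$$k\asymp\ell^2\asymp1/\mu,\qquad1\le\sum_{j\le k}j^{-d/2}\le C\varrho,\qquad n\to\infty\ \text{ as }\lambda\to0,\text{ uniformly in }\mu.\tag{4.1}$$
Divide each cell into congruent cubes $Q$, with side length of order one, so small that $v\ge v(0)/2$ on $Q-Q$.

A random set $D$ of cells, edges or faces is *$p$-sparse* if $\mathbb P(S\subset D)\le p^{|S|}$ for every deterministic $S$. It is *negligible* if $p\to0$ as $\lambda\to0$, uniformly in $\mu$ and large $L$. We use three elementary facts:

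- A union of $r$ sets that are $p$-sparse is $rp^{1/r}$-sparse.
- The neighbourhood of fixed lattice radius of a $p$-sparse set is $p'$-sparse, with $p'\to0$ as $p\to0$.
- The same conclusion holds if the defining bound is known only for sets $S$ with a fixed minimal separation.

### 4.1. Expectations in perturbed states

Let $K=\bigoplus_N(H_N^0-\mu N)$. We consider perturbations
$$K'=\sum_i\big(-\Delta_i-m(x_i)\big)+\sum_{i<j}w(x_i,x_j),\qquad0\le m\le2\mu,\quad\tfrac12\lambda v(x-y)\le w(x,y)\le\lambda v(x-y),\tag{4.2}$$
with symmetric $w$. We write $\langle\cdot\rangle'$ for the Gibbs state of $K'$ and $\rho'$ for its density. The particle numbers in a cell $z$ and in a cube $Q$ are $N_z$ and $N_Q$.

**Lemma 4.1 (Local densities).** *For every $K'$ as in (4.2), the following hold.*

1. *For every smooth real $f$ with $\|f\|_2=1$, we have $\int mf^2\le\|\nabla f\|_2^2+2\lambda\int(v*f^2)\rho'$.*
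2. *For every cell $z$, we have $\langle N_z\rangle'\le C\varrho\ell^d$ and $\sum_{Q\subset z}\langle N_Q^2\rangle'\le C\varrho^2\ell^d$.*

*Proof.* Let $a=a(f)$ be the annihilation operator of a smooth normalised $f$, possibly complex. The potentials are bounded in each sector, and superstability makes the following sums absolutely convergent.

In an eigenbasis of $K'$, let $\mathfrak m$ be the measure that gives the mass $e^{-\beta E_\alpha}|\langle\alpha'|a|\alpha\rangle|^2/{\rm Tr}\,e^{-\beta K'}$ to the point $E_\alpha-E_{\alpha'}$. Then $\int(e^{\beta E}-1)\,d\mathfrak m=\langle[a,a^*]\rangle'=1$, and
$$n_f:=\langle a^*a\rangle'=\int d\mathfrak m,\qquad X_f:=\langle a^*[a,K']\rangle'=\int E\,d\mathfrak m,\qquad c_f:=\langle[[a,K'],a^*]\rangle'=\int E(e^{\beta E}-1)\,d\mathfrak m.$$
Clearly $c_f\ge0$. Chebyshev's inequality for two increasing functions and Jensen's inequality give
$$X_f\le n_fc_f,\qquad\beta X_f\le n_f\log(1+1/n_f)\le1.\tag{4.3}$$
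The double commutator consists of a one-body term, a direct term and an exchange term. Since $|\langle a_y^*a_x\rangle'|^2\le\rho'(x)\rho'(y)$, the exchange term is at most the direct term. Hence
$$0\le c_f\le\|\nabla f\|_2^2-\int m|f|^2+2\lambda\int(v*|f|^2)\rho',\tag{4.4}$$
which proves (1).

For (2), choose a smooth normalised $\phi>0$ with $\phi^2\asymp\ell^{-d}e^{-|x-z|/\ell}$ and $|\nabla\phi|\le C\phi/\ell$. Put $\bar\rho=\int\phi^2\rho'$. We apply the above to $f=\phi e^{ipx}$ for $p\in\frac{2\pi}L\mathbb Z^d$. Parseval's identity and the formula ${\rm Re}\,\phi^2(-\Delta)=\phi(-\Delta)\phi-|\nabla\phi|^2$ give
$$L^{-d}\sum_p(X_p-p^2n_p)=I-\int(m\phi^2+|\nabla\phi|^2)\rho',\qquad I=\Big\langle\sum_{i\ne j}\phi(x_i)^2w(x_i,x_j)\Big\rangle'.$$
We bound the summands on the left in three cases:

- If $p^2\le\mu$, the summand is at most $1/\beta$, by (4.3).
- If $n_p>(e^{\beta p^2}-1)^{-1}$, it is negative, again by (4.3).
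- Otherwise it is at most $C(\mu+\lambda\bar\rho)(e^{\beta p^2}-1)^{-1}$, by (4.3) and (4.4).

By (4.1), $L^{-d}\sum_{p^2>\mu}(e^{\beta p^2}-1)^{-1}\le C\varrho$. Therefore $I\le C\lambda\varrho(\bar\rho+\varrho)$.

Now let $\Sigma=\sum_Q(\max_Q\phi^2)\langle N_Q^2\rangle'$. The choice of the cubes gives $\Sigma\le CI/\lambda+C\bar\rho$, and Cauchy–Schwarz gives $\bar\rho\le C\sqrt\Sigma$. Thus $\Sigma\le C\varrho(\sqrt\Sigma+\varrho)$. This yields $\Sigma\le C\varrho^2$ and $\bar\rho\le C\varrho$. ∎

### 4.2. Sparsity of atypical cells

Convexity of the logarithm of the partition function gives
$$\frac{{\rm Tr}\,e^{-\beta K'}}{{\rm Tr}\,e^{-\beta K}}\le e^{\beta\langle K-K'\rangle'}.\tag{4.5}$$

**Lemma 4.2 (Exponential moments).** *Let $u$ be smooth, let $q\ge u/\beta+|\nabla u|^2$ be bounded, and put $K'=K-\sum_iq(x_i)$. Then $\mathbb E\exp\sum_xu(x)\le\exp(\beta\int q\rho')$, where the sum is over all particles.*

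*Proof.* Fix a sector, and let $U=\sum_iu(x_i)$ and $T_t=e^{tU/\beta}e^{-tK}$. Then $\dot T_t=-K_tT_t$, where
$${\rm Re}\,K_t=K-(t/\beta)^2|\nabla U|^2-U/\beta\ge K'.$$
Differentiate the squared norm of a vector in the $r$-th exterior power. This shows that the product of the $r$ largest singular values of $T_\beta$ is at most the product of the $r$ largest eigenvalues of $e^{-\beta K'}$. Weak logarithmic majorisation implies ${\rm Tr}\,T_\beta\le{\rm Tr}\,e^{-\beta K'}$. Sum over the sectors and use (4.5). ∎

Let $N_Q(t)$ be the number of legs that are in $Q$ at time $t$, and put $\mathcal E_z=\int_0^\beta\sum_{Q\subset z}N_Q(t)^2\,dt$. A loop is *long* if it has more than $k$ legs. Let $N_z^{>}$ be the number of particles in $z$ that lie on long loops.

**Lemma 4.3 (Typical cells).** *The set of cells that violate one of the bounds*
$$\mathcal E_z\le C\varrho^2\ell^d,\qquad N_z\le Ckn,\qquad N_z^>\ge ckn\tag{4.6}$$
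*is negligible. Moreover, for some constant $\kappa>0$ and every set $S$ of cells,*
$$\mathbb E\exp\Big(\frac\kappa k\sum_{z\in S}N_z\Big)\le e^{Cn|S|}.\tag{4.7}$$

*Proof.* For small $\kappa$, the operator $K'=K-\kappa\lambda\sum_{z\in S}\sum_{Q\subset z}N_Q^2$ has the form (4.2). The Feynman–Kac formula, (4.5) and Lemma 4.1(2) give $\mathbb E\exp(\kappa\lambda\sum_S\mathcal E_z)\le e^{Cn|S|}$.

For (4.7), apply Lemmas 4.2 and 4.1(2) with $u=\kappa\beta\mu\psi$. Here $\psi\in[0,1]$ equals one on the cells of $S$, vanishes outside their neighbours, and satisfies $|\nabla\psi|\le C/\ell$. Since $\lambda\varrho^2\ell^d\asymp n\to\infty$, Markov's inequality now handles the first two bounds in (4.6).

For the third bound, let $f_z$ be a normalised rescaling of a fixed bump function, supported in the middle of the cell $z$. Put $\chi_z=\ell^d\,v*f_z^2$. For large $A$, this function is supported in $z$, and
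$$\int\chi_z=\ell^d,\qquad\chi_z\le C,\qquad|\nabla\chi_z|^2\le C\chi_z/\ell^2,$$
with $C$ independent of $A$. Apply Lemma 4.2 with
$$u=-\kappa\beta\mu\sum_S\chi_z,\qquad q=-\kappa(1-C\kappa)\mu\sum_S\chi_z.$$
Lemma 4.1(1) gives $\int\chi_z\rho'\ge\frac12\varrho\ell^d(1-C\kappa-C/A)$. Fix $\kappa$ and $1/A$ small in terms of $\varepsilon$. By Markov's inequality, the cells with
$$\sum_x\chi_z(x)\le(1-\tfrac\varepsilon8)\tfrac12\varrho\ell^d$$
form an $e^{-cn}$-sparse set.

It remains to bound the contribution of loops that are not long. Since $v\ge0$, the factorial moment measures of the loop process are bounded by $\nu^{\otimes r}$. Hence $\mathbb E\exp\sum_{\rm loops}F\le\exp\int(e^F-1)\,d\nu$ for all $F\ge0$. Under $\nu$, the particle density in loops with at most $k$ legs tends, as $L\to\infty$, to
$$\sum_{j\le k}e^{\beta\mu j}(4\pi\beta j)^{-d/2}\le\rho_*+Ck^{1-d/2}\le\Big(1-\frac\varepsilon3+\frac Cn\Big)\frac\varrho2.$$
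On such a loop, let $F$ be $\kappa/k$ times the sum of $\sum_S\chi_z$ over its particles. On long loops let $F=0$. Then $F\le C\kappa$. For small $\kappa$, it follows that the cells in which these loops contribute more than $(1-\frac\varepsilon4)\frac12\varrho\ell^d$ to $\sum_x\chi_z(x)$ form an $e^{-cn}$-sparse set.

Outside these two sets, $N_z^>\ge c\varrho\ell^d\asymp kn$. ∎

### 4.3. Arcs

Mark each particle independently with probability $\theta=1/(2k)$. If a marked particle is followed on its loop by $k$ unmarked ones, we call the $k$ legs joining them an *arc*. Distinct arcs share no particle.

We use the following standard property of the loop representation [G70]. If $r$ such pieces are cut out, they carry the measure $\prod_ie^{\mu\tau}W^\tau_{x_i,y_i}\,dx_i\,dy_i$. The remainder consists of loops and of open paths joining the $y$'s to the $x$'s in all possible ways. Its measure is symmetric in $y_1,\dots,y_r$. Its total weight, including its own interaction, is
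$$Z_L(\mu,0)\,\langle a^*_{y_1}\cdots a^*_{y_r}a_{x_r}\cdots a_{x_1}\rangle,\tag{4.8}$$
where $\langle\cdot\rangle$ is the Gibbs state of $K$.

The *area* of a path is the signed area between its projection and the chord of that projection. For a bridge from $x$ to $y$ of duration $\tau$, the area has second moment at most $C\tau(\tau+|x-y|^2)$.

Let $R$ be large. An arc starting in the cell $z$ is *wild* if it leaves the ball of radius $(R-1)\ell$ around $z$, or if its area exceeds $R^2\ell^2$ in modulus.

**Lemma 4.4 (Supply of arcs).** *There are constants $c_1,C$, independent of $R$, such that the following hold.*

1. *The cells in which fewer than $c_1n$ or more than $Cn$ arcs start form a negligible set.*
2. *The cells in which more than $c_1n/2$ wild arcs start form a $CR^{-2}$-sparse set.*

*Proof.* (1) Condition on the loops, and suppose that all cells in $S$ satisfy (4.6). The upper bound is a binomial tail estimate for the marks.

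For the lower bound, note that each particle of a long loop starts an arc with probability $\theta(1-\theta)^k\ge\theta/2$. Cut every long loop into consecutive blocks of between $k$ and $2k$ particles. At most two arcs start in a block, and they are determined by the marks in this block and the next. Colour the blocks with three colours so that adjacent blocks differ. Blocks of the same colour then give independent contributions. By Hölder's inequality, the number $X$ of arcs starting in $S$ satisfies
$$\mathbb E[e^{-X/3}\mid\text{loops}]\le e^{-cn|S|}.$$
This proves (1).

(2) Let $X_z$ count the wild arcs starting in $z$, and let $S=\{z_1,\dots,z_r\}$. For $x$ in the cell $z$ and $y$ in a cell $z'$, Chebyshev's inequality gives
$$W^\tau_{x,y}(\text{wild})\le CR^{-2}\ell^{-d}e^{-c|z-z'|^2/\ell^2}.$$
In $\mathbb E\prod_SX_z$, drop all interactions of the $r$ selected arcs and use (4.8). With $a_z=a(\ell^{-d/2}\mathbf 1_z)$, this gives
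$$\mathbb E\prod_{z\in S}X_z\le\Big(\frac C{kR^2}\Big)^r\sum_{z'_1,\dots,z'_r}\Big\langle\prod_ia^*_{z_i'}\prod_ia_{z_i}\Big\rangle\prod_ie^{-c|z_i-z_i'|^2/\ell^2}.$$

Let $r_z$ be the number of indices $i$ with $z_i'=z$. By (4.7) and Jensen's inequality, $\mathbb E\exp(\frac\kappa{kn}\sum_{S'}N_z)\le e^{C|S'|}$ for every $S'$. Hence $\mathbb E\prod_zN_z^{r_z}\le(Ckn)^r\prod_zr_z!$. By Cauchy–Schwarz, the expectation in the last display is at most $(Ckn)^r\prod_z\sqrt{r_z!}$.

Since the $z_i$ are distinct,
$$\sum_{i:z_i'=z}|z_i-z|^2/\ell^2\ge cr_z^{1+2/d}-Cr_z.$$
Half of the Gaussian factor therefore absorbs the factorials, at a cost $C^r$. We obtain $\mathbb E\prod_SX_z\le(CnR^{-2})^r$, and Markov's inequality gives (2). ∎

## 5. From loops to currents

Let $\mathbb T$ be a disjoint union of finitely many copies of the graph $(\mathbb Z/N\mathbb Z)^2$. Edges are oriented in the positive coordinate directions, and $|\mathbb T|$ is the number of faces.

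A *current model* on $\mathbb T$ is a random pair $(b,J)$, where $J$ is an integer-valued function on the edges. We require that, given $b$, the law of $J$ is proportional to
$$\mathbf 1\{{\rm div}\,J=q\}\prod_ew_e(J_e).$$
Here $q$ and the $w_e$ depend on $b$, and each $w_e$ is log-concave and supported on a finite interval. An edge is *$M$-flat* if
$$w_e(J_e+3M)\,w_e(J_e-3M)\ge e^{-1/M}w_e(J_e)^2.$$
A *character of flux $\varphi$* is a function $\chi(J)=\prod_eU_e^{J_e}$, where $|U_e|=1$ and the oriented product of the $U_e$ around every face is $e^{i\varphi}$.

**Proposition 5.1 (Reduction to a current model).** *Fix $M\in\mathbb N$ and $p>0$. For sufficiently small $\lambda$, there is a current model on the horizontal layers of the lattice of cells with two properties. Its edges that are not $M$-flat form a $p$-sparse set. Furthermore,*
$$|\mathbb E\,{\rm Hol}|\le e^{C'B^2L^d}\,\mathbb E\big|\mathbb E[\chi(J)\mid b]\big|$$
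*for a character $\chi$ of flux $B\ell^2$, where $C'$ does not depend on $B$ or $L$.*

### 5.1. Interaction of a bridge

A path with $k$ legs that starts in the cell $z$ is *tame* if it stays within distance $3R\ell$ of $z$ and its area is at most $R^2\ell^2$ in modulus.

**Lemma 5.2.** *Let $\omega$ be a Brownian bridge of duration $\tau$ from a point of the cell $z$ to a point within distance $(R+1)\ell$ of $z$. For large $R$, it is tame with probability at least $\frac12$. Moreover, the following hold.*

1. *$\mathbb E\Phi(\omega)\le C$, and $\mathbb E\Phi(\omega,\omega')\le C$ for every fixed path $\omega'$ with $k$ legs.*
2. *$\mathbb E\Phi(\omega,\omega')\le C/n$ for every independent bridge $\omega'$ of duration $\tau$.*
3. *$\mathbb E[\mathbf 1_{\rm tame}\Phi(\omega,\eta)]\le C_R$ for every family $\eta$ of legs that satisfies the first bound of (4.6) in all cells within distance $4R\ell$ of $z$.*

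*Proof.* The first assertion follows from Chebyshev's inequality.

Put $s_j=\min(j,k+1-j)$ and $h(x)=\mathbb Ev(\omega_j(t)-x)$, where $\omega_j$ is the $j$-th leg. The Gaussian density bound gives $h\le Cs_j^{-d/2}$, and clearly $\sum_Q\max_Qh\le C$. The same density bound holds for the difference of two legs that are $j$ steps apart.

The expectations in (1) are therefore at most $C\lambda k\sum_js_j^{-d/2}\le C\lambda k\varrho\le C$. The one in (2) is at most $C\lambda(\sum_js_j^{-d/4})^2\le C\lambda\ell^{4-d}\le C/n$.

For (3), note that $\sum_Q\max_Qh^2\le Cs_j^{-d/2}$. By Cauchy–Schwarz, the expectation is at most
$$C_R\lambda\sum_js_j^{-d/4}(\varrho^2\ell^d)^{1/2}\le C_R\lambda\varrho\ell^2\le C_R.\qquad∎$$

### 5.2. Proof of Proposition 5.1

*Step 1: erasing arcs.* A *label* at a cell $z$ is a pair $(e,z')$, where $e$ is one of the $d$ lattice edges with tail $z$ and $z'$ is an endpoint of $e$. The label is *admissible* for an arc starting in $z$ if the arc is tame and ends within distance $R\ell$ of $z'$. If the arc is not wild, all $2d$ labels are admissible.

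Independently for each arc, assign each admissible label with probability $N_0/n$, and otherwise assign no label. The constant $N_0$ is chosen below. Erase the labelled arcs, but keep their *sources* $(x_i,e_i)$ and, as a separate set, their *sinks* $(y_j,z_j)$. Let $b_0$ consist of these two sets and the remaining marked configuration $\eta$.

Call $i$ and $j$ *compatible* if $z_j$ is an endpoint of $e_i$. For such pairs, define a number $K_{ij}>0$ and a probability measure $P_{ij}$ by
$$K_{ij}P_{ij}(d\omega)=W^\tau_{x_i,y_j}(d\omega)\,\mathbf 1_{\rm tame}\,e^{-\Phi(\omega)-\Phi(\omega,\eta)}.$$
Every erased arc carries the same factor from its marks and its label. The arcs inside $\eta$ can be identified from $b_0$, since every erased arc begins with a mark. By the symmetry stated before (4.8), the erased arcs therefore have the following law given $b_0$. They join the sources to the sinks along a compatible bijection $\sigma$, with weight
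$$\prod_iK_{i\sigma(i)}P_{i\sigma(i)}(d\omega_i)\prod_{i<i'}e^{-\Phi(\omega_i,\omega_{i'})}.$$

We always have $K_{ij}\le C\ell^{-d}$. By Lemma 5.2 and Jensen's inequality, $K_{ij}\ge c_0\ell^{-d}$ if all cells within distance $4R\ell$ of the cell of $x_i$ satisfy (4.6). Here $c_0=c_0(R)>0$.

Call a source $i$ *regular* if $K_{ij}\ge c_0\ell^{-d}$ for all compatible $j$, and at most $N_2$ sources lie within distance $20R\ell$ of $x_i$. For regular $i$, the measure $P_{ij}$ is at most $C_R$ times the law of a bridge.

*Step 2: auxiliary variables.* Put $\omega_{i\sigma(i)}=\omega_i$. For all other compatible pairs, draw $\omega_{ij}$ independently from $P_{ij}$. Draw $V_i$ uniformly from $[0,K_{i\sigma(i)}]$ and $V_{ii'}$ uniformly from $[0,e^{-\Phi(\omega_i,\omega_{i'})}]$. Given $b_0$, the joint law of these variables and $\sigma$ is proportional to
$$\prod_{i,j}P_{ij}(d\omega_{ij})\,dV\,\prod_i\mathbf 1\{V_i<K_{i\sigma(i)}\}\prod_{i<i'}\mathbf 1\big\{V_{ii'}<e^{-\Phi(\omega_{i\sigma(i)},\omega_{i'\sigma(i')})}\big\}.\tag{5.1}$$

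A pair $\{i,i'\}$ is *harmless* if $V_{ii'}<\min_{j,j'}e^{-\Phi(\omega_{ij},\omega_{i'j'})}$. A source is *free* if it is regular, $V_i<c_0\ell^{-d}$, and all its pairs are harmless. Toss a fair coin for every source. The free sources showing heads are *active*.

Let $b$ consist of $b_0$, all $\omega_{ij}$, all $V$'s, the coins, and the values of $\sigma$ on inactive sources. In (5.1), every indicator involving an active source equals one identically. Given $b$, the remaining part of $\sigma$ is therefore uniform among compatible bijections.

Let $n_e$ be the number of active sources with edge $e$, and let $J_e$ be the number of them that are matched to the head of $e$. Let $m_z$ be the number of remaining sinks at $z$. The possible $J$ are those with
$$\sum_{e:\,{\rm head}(e)=z}J_e+\sum_{e:\,{\rm tail}(e)=z}(n_e-J_e)=m_z\quad\text{for all }z.$$
Each of them arises from $\prod_e\binom{n_e}{J_e}\prod_zm_z!$ bijections. If $d=3$, we add the values of $J$ on vertical edges to $b$. We then have a current model with $w_e=\binom{n_e}{\cdot}$.

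*Step 3: sparsity.* There is $N_1=N_1(M)$ such that $e$ is $M$-flat whenever $J_e\ge N_1$ and $n_e-J_e\ge N_1$. It therefore suffices that, outside a sufficiently sparse set of cells, every label is carried by at least $N_1$ active sources.

We list the possible obstructions, choosing the constants in the order shown. Each choice makes the corresponding set as sparse as required.

1. Cells with more than $c_1n/2$ wild arcs. Choose $R$ large, using Lemma 4.4(2).
2. Cells whose sources are regular and in which every label occurs at least $N_4$ times, but some label has fewer than $N_1$ sources with $V_i<c_0\ell^{-d}$ and heads. Given $b_0$ and $\sigma$, these tests are independent and succeed with probability at least $c_0/C$. Choose $N_4$ large.
3. Cells with at least $c_1n/2$ arcs that are not wild, in which some label occurs fewer than $N_4$ times. Choose $N_0$ large.
4. The $40R\ell$-neighbourhood of the cells with at most $Cn$ arcs, more than $N_3$ of which are labelled. Choose $N_3$ large, and put $N_2=(50R)^dN_3$.
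5. The $40R\ell$-neighbourhood of the negligible sets in Lemmas 4.3 and 4.4(1). Choose $\lambda$ small.
6. Cells $z$ that contain a source with a non-harmless pair, although the set $I_z$ of sources within distance $8R\ell$ of $z$ consists of regular sources.

Outside the sets (4) and (5), all sources in $I_z$ are regular. So the list is complete, and it remains to show that the set (6) is negligible.

Let the cells of $S$ have mutual distance larger than $30R\ell$. Condition on $b_0$, on $\sigma$, and on the arcs $\omega_i$ with $i\notin\bigcup_SI_z$. By (5.1), the variables belonging to different sets $I_z$ are now independent. In each of them, the law is a product measure conditioned on the pair indicators.

By Jensen's inequality and Lemma 5.2(1), the conditioning event has probability at least $e^{-C(R,N_2)}$. Under the product measure, the probability that a source in $z$ has a non-harmless pair is at most $\sum\mathbb E\Phi(\omega_{ij},\omega_{i'j'})$. This sum has at most $N_2^4$ terms, and each is at most $C_R/n$ by Lemma 5.2(2). Since $n\to\infty$, the set (6) is negligible.

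*Step 4: the phases.* For $\delta\in(0,1)$ and real $t$, define $\psi_\delta(t)$ by
$$e^{it}=(1-\delta)+\delta\,\psi_\delta(t).\qquad\text{Then }|\psi_\delta(t)|\le e^{t^2/(2\delta^2)}.\tag{5.2}$$
Replace an arc $\omega_{ij}$ by the polygon through $x_i$, the tail of $e_i$, $z_j$ and $y_j$. This changes the holonomy by a factor $e^{iBa_{ij}}$ with $|a_{ij}|\le C_R\ell^2$. The first and last segments of the polygons are determined by $b_0$.

For each free source, we use (5.2) with $\delta=\frac12$. The expectation does not change if $e^{iBa_{i\sigma(i)}}$ is replaced by $1$ on heads and by $\psi_{1/2}(Ba_{i\sigma(i)})$ on tails.

The middle segments of the active sources that lie on horizontal edges produce a character $\chi(J)$ of flux $B\ell^2$. All other factors are determined by $b$. Each cell has at most $N_2$ free sources, so the product of these factors has modulus at most $e^{C'B^2L^d}$. ∎

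## 6. The characteristic function of a current model

The notation in this section is independent of Sections 4 and 5, apart from the definitions of sparsity and those preceding Proposition 5.1. All constants are absolute.

**Theorem 6.1 (Vortex bound for currents).** *There are $M\in\mathbb N$ and $p,c,\varphi_0>0$ with the following property. Consider a current model whose edges that are not $M$-flat form a $p$-sparse set. If $\chi$ has flux $\varphi$, where $0<|\varphi|\le\varphi_0$ and $N\ge1/|\varphi|$, then*
$$\mathcal I:=\mathbb E\big|\mathbb E[\chi(J)\mid b]\big|\le\exp\big(-c\,|\mathbb T|\,|\varphi|\log(1/|\varphi|)\big).$$

By complex conjugation we may assume $\varphi>0$. We identify faces with their centres. Faces in different tori have infinite distance.

For a function $g$ on the faces, $({\rm curl}\,g)_e$ is its value to the left of $e$ minus its value to the right. Then ${\rm div}\,{\rm curl}\,g=0$ and $\chi({\rm curl}\,\mathbf 1_f)=e^{i\varphi}$.

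We will choose a large integer $m$, then a large $a_0$, then a large $M$, and finally small $p$ and $\varphi_0$.

### 6.1. Passing to real heights

Let $u_f$ be independent and uniform on $[0,1)$. Put $x=(J,u)$ and $Y=J+{\rm curl}\,u$. Real functions $g$ on the faces act by
$$T_g(J,u)=\big(J+{\rm curl}\lfloor u+g\rfloor,\ u+g-\lfloor u+g\rfloor\big).$$
This group action preserves ${\rm div}\,J$ and the product of counting and Lebesgue measure. It adds ${\rm curl}\,g$ to $Y$. The function $\hat\chi(x)=\chi(J)e^{i\varphi\sum u_f}$ satisfies
$$\hat\chi(T_gx)=e^{i\varphi\sum_fg(f)}\hat\chi(x).\tag{6.1}$$

Let $\Xi(t)=1/(1-t^2)$ for $|t|<1$, and $\Xi(t)=\infty$ otherwise. Independently of everything else, draw i.i.d. variables $\xi_e$ with density proportional to $e^{-\Xi(\xi/M)}$. Put $\zeta_e=Y_e-\xi_e$.

We will reveal information step by step and sometimes move $x$. The *history* contains $b$ and $\zeta$. It determines a set of *blocked* edges and a set of *charged* faces. A function of $x$ is *invariant* if it is unchanged by every $T_g$ for which ${\rm curl}\,g=0$ on blocked edges and $g$ is integer-valued on charged faces. We will maintain two properties.

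**(I)** Given the history, $x$ has a density proportional to $F(x)\prod_{e\text{ unblocked}}G_e(Y_e)$ on $\{{\rm div}\,J=q\}$. Here $F$ is invariant, and $G_e(y)=e^{-\Xi((y-\zeta_e)/M)+L_e(y)}$ with $L_e$ affine. On unblocked edges we still have $Y_e-\zeta_e=\xi_e$.

**(II)** We have $\mathcal I=\mathbb E[\psi(x)\hat\chi(x)]$, where $\psi$ is an invariant function determined by the history and $|\psi|\le e^{M^2\varphi^2|\mathbb T|}$.

**Lemma 6.2 (Initial state).** *There is an initial history satisfying (I) and (II) in which both faces of every blocked edge are charged. Its set $\mathcal C_0$ of charged faces is $p'$-sparse, where $p'\to0$ as $M\to\infty$ and $p\to0$.*

*Proof.* Extend $\log w_e$ to a concave piecewise linear function. Let $L_e$ be its chord over $[\zeta_e-M-1,\zeta_e+M+1]$, with $L_e=-\infty$ if this interval leaves the support. The interval contains $J_e$. Leave $e$ unblocked with probability $e^{L_e(J_e)}/w_e(J_e)$. Otherwise block it and charge its two faces.

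Since $J=Y-{\rm curl}\,u$, we have
$$\prod_{e\text{ unblocked}}e^{L_e(J_e)}=\prod_{e\text{ unblocked}}e^{L_e(Y_e)}\prod_fe^{-\alpha_fu_f}.$$
Here $\alpha_f$ is the signed sum of the slopes of $L_e$ over the unblocked edges around $f$. Charge $f$ with probability $1-e^{\alpha_fu_f-|\alpha_f|}$. If this does not happen, the weight of $f$ becomes the constant $e^{-|\alpha_f|}$.

Finally, charge each face independently with probability $1/M$. Record all these decisions in the history. Then (I) holds.

For (II), write $\mathcal I=\mathbb E[\psi_0(b)\chi(J)]$ with $|\psi_0|=1$. Since $\chi(J)=\hat\chi(x)\prod_fe^{-i\varphi u_f}$, it suffices to apply (5.2) with $\delta=1/M$ to each factor, using the last family of coins.

It remains to prove sparsity. On a flat edge, $\log w_e$ is within $1/M$ of a supporting line at $J_e$, throughout $[J_e-3M,J_e+3M]$. Such an edge is blocked with probability at most $1/M$. Moreover, the slope of $L_e$ is within $1/M$ of the slope of this line.

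For a face with four flat edges, let $s_f$ be the signed sum of the slopes of the supporting lines. If $|s_f|>M^{-1/2}$, then adding one of $\pm M\,{\rm curl}\,\mathbf 1_f$ to $J$ multiplies the weight by at least $e^{\sqrt M-4}$. We can do this simultaneously for all faces in a set $S$ with no two adjacent. So all of them have four flat edges and $|s_f|>M^{-1/2}$ with probability at most $(2e^{4-\sqrt M})^{|S|}$.

Any other face with four flat, unblocked edges has $|\alpha_f|\le M^{-1/2}+4/M$. It is charged with conditional probability $O(M^{-1/2})$, independently of the other faces. ∎

### 6.2. One resampling step

Let $g$ be determined by the history, with ${\rm curl}\,g\not\equiv0$ and ${\rm curl}\,g=0$ on all blocked edges. We use two kinds of such functions.

- *Discharging:* $\sum_fg(f)=0$, and $g$ vanishes outside a disc $D$ and on the faces at its boundary. It equals one on all charged faces in $D$.
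- *Cancelling:* $\varphi\sum_fg(f)=2\pi$, and $g$ vanishes on all charged faces.

Let $G(x)$ be the product of the $G_e(Y_e)$ over the support of ${\rm curl}\,g$, and let $\tilde G(x)=\min_{0\le t\le1}G(T_{tg}x)$.

An *attempt* along $g$ draws $s$ uniformly from $[0,1]$ and *succeeds* with probability $\tilde G(T_{-sg}x)/G(x)$. A failure is *smooth* if
$$G(T_{mg}x)\,G(T_{-mg}x)\ge e^{-1}G(x)^2.\tag{6.2}$$
The history records only whether the attempt was a success, a smooth failure or another failure. We then proceed as follows.

- After a failure, block the support of ${\rm curl}\,g$.
- After a discharging success, replace $x$ by $T_{-sg}x$, block all edges between faces of $D$, and remove all charges in $D$.
- After a cancelling success, set $\psi=0$ and stop.

**Lemma 6.3 (Attempts).** *An attempt preserves (II), and it preserves (I) unless the procedure stops. Given the history, a smooth failure has probability at most $2/m$.*

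*Proof.* A failure multiplies the density by a function of $Y$ on the newly blocked edges. So it preserves (I).

For a function $h$, write $\bar h(x)=\int_0^1h(T_{sg}x)\,ds$. We omit the factors $G_e$ outside the support of ${\rm curl}\,g$, since they are constant along $T_{sg}$. The contribution of successes to $\mathbb E[\psi\hat\chi]$ is then proportional to $\int\tilde G\,\overline{F\psi\hat\chi}$.

In the cancelling case, $F\psi$ is constant along $T_{sg}$. The contribution therefore vanishes, by (6.1).

In the discharging case, $\hat\chi$ is constant along $T_{sg}$. The new density is proportional to $\tilde G\bar F$, and we replace $\psi$ by $\overline{F\psi}/\bar F$. To check invariance, let $g'$ be allowed for the new blocked and charged sets. Then $g'$ equals a constant $\alpha$ on $D$, and $g'-\alpha g$ is allowed for the old sets. Hence
$$F(T_{sg}T_{g'}x)=F(T_{(s+\alpha)g}x).$$
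This is $1$-periodic in $s$, so $\bar F$ is invariant. The same holds for $\overline{F\psi}$.

For the last assertion, condition on the orbit $(T_{jg}x)_{j\in\mathbb Z}$. On it, $F$ is constant. The position $j$ therefore has a law proportional to the log-concave sequence $G_j=G(T_{jg}x)$.

If (6.2) holds at $j$, then $G_{j+i}G_{j-i}\ge e^{-1}G_j^2$ for $1\le i\le m$. It follows that $\sum_iG_i\ge mG_j$. The probability of failure at $j$ is at most
$$\frac{(G_j-G_{j-1})_++(G_j-G_{j+1})_+}{G_j}.$$
By unimodality, the numerators summed over all $j$ satisfying (6.2) give at most twice the largest such $G_j$. This is at most $\frac2m\sum_iG_i$. ∎

We also need a criterion for (6.2) that depends only on the noise. Put $\varsigma_e=1-|\xi_e|/M$, so that $\mathbb P(\varsigma_e<t)\le Ce^{-1/(2t)}$. A lattice square of side $r$ is *rough* if, over its edges,
$$\min_e\varsigma_e<r^{-1/6}\qquad\text{or}\qquad\sum_e\varsigma_e^{-3}>C_0r^2.$$
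For large $C_0$, a union bound and Hoeffding's inequality for the truncated variables give
$$\mathbb P(\text{a given square of side }r\text{ is rough})\le Ce^{-r^{1/7}}.\tag{6.3}$$

Suppose that the support of ${\rm curl}\,g$ is covered by squares $Q$ of side $r$ that are not rough, and that
$$|{\rm curl}\,g|\le\gamma_Q\le r^{-1/2}\ \text{ on }Q,\qquad\sum_Q\gamma_Q^2r^2\le C_1.\tag{6.4}$$
The affine terms $L_e$ cancel in (6.2), and $\Xi''(t)\le C(1-|t|)^{-3}$. Therefore
$$\log\frac{G(x)^2}{G(T_{mg}x)G(T_{-mg}x)}\le CC_0C_1\frac{m^2}{M^2}.$$
So (6.2) holds once $M$ is large in terms of $m$ and $C_1$. In both applications below, $C_1$ is an absolute constant.

### 6.3. Thinning out the charged faces

Put $a_{j+1}=a_j^{1.3}$, $b_j=a_j^{1.1}$ and $d_j=a_j^{1.2}$. Let $j_*$ be the first level with $a_{j_*}\ge\varphi^{-1/20}$. We carry out the following construction for $j=0,\dots,j_*-1$. Let $\mathcal C_j$ be the charged set at the beginning of level $j$.

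A face $z\in\mathcal C_j$ is *isolated* if no $z'\in\mathcal C_j$ satisfies $a_j<|z-z'|\le d_j$. Choose a maximal set of isolated faces with mutual distances larger than $a_j$, and call them *centres*. Their mutual distances then exceed $d_j$. The disc of radius $b_j$ around a centre is a *hole* of level $j$. At the end of the level, all edges inside these holes are blocked.

To obtain functions that are constant on holes, define a map $\Psi_j$ on each continuous torus. It is the identity at distance more than $d_j/2$ from all centres. Around a centre it is radial: it sends the radii in $[0,2b_j]$ to $0$ and maps $[2b_j,d_j/2]$ linearly onto $[0,d_j/2]$. Its Lipschitz constant is at most $(1-4b_j/d_j)^{-1}$, and it moves points by at most $2b_j$.

For large $a_0$, the composition $\Psi^{(j)}=\Psi_{j-1}\circ\dots\circ\Psi_0$ therefore has three properties:

- It is $2$-Lipschitz.
- It moves points by at most $a_j/10$.
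- It is constant on every hole of level $i<j$. Indeed, $\Psi^{(i)}$ maps such a hole into the disc that $\Psi_i$ collapses.

At a centre $z$ of level $j$, we make attempts at the radii $r=2a_j6^i\le b_j/5$, in increasing order, until one succeeds. There are at least $(\log a_j)/20$ such radii.

For the radius $r$, put $y=|\Psi^{(j)}(\cdot)-z|/r$ and
$$g^1=\min\{1,(2-y)_+\},\qquad g^2=(1-|y-3|)_+,\qquad g=g^1-\frac{\sum g^1}{\sum g^2}\,g^2.$$
Both sums are of order $r^2$, so $|{\rm curl}\,g|\le C/r$. The curl is supported at distances between $0.8r$ and $4.2r$ from $z$.

This $g$ is a discharging function, with the hole as its disc $D$. It is constant on earlier holes and on the supports of earlier attempts at this level. Furthermore, every initially blocked edge either lies in a hole or still has two charged faces. In the second case, $g$ has the same value on both, because $z$ is isolated.

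Condition (6.4) holds with a single square of side about $10r$.

**Lemma 6.4 (Few charges survive).** *For $j\le j_*$ and every set $S$ of faces with mutual distances larger than $a_j$, we have $\mathbb P(S\subset\mathcal C_j)\le a_j^{-60|S|}$.*

*Proof.* If $z\in\mathcal C_{i+1}$, then one of the following occurs.

- (α) Both $z$ and some $z'$ with $a_i<|z-z'|\le d_i$ lie in $\mathcal C_i$.
- (β) There is a centre of level $i$ within distance $a_i$ of $z$ at which all attempts were smooth failures.
- (γ) There is a rough square, with side between $a_i$ and $3b_i$, inside the disc of radius $3b_i$ around $z$.

Iterating (α) produces, for each $z\in S$, a binary tree. Its leaves are elements of $\mathcal C_0$ or events of type (β) or (γ). By induction, a tree for $z\in\mathcal C_i$ lies within distance $a_i/3$ of $z$, together with the regions of its leaves. So distinct leaves have disjoint regions.

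Fix such a forest. Choose $m$ with $(2/m)^{1/20}\le e^{-160}$. By Lemmas 6.2 and 6.3, all its initial leaves and (β)-leaves occur with probability at most a product. The product has a factor $p'$ for each initial leaf and a factor $a_i^{-160}$ for each (β)-leaf of level $i$.

The (γ)-leaves are independent of each other. By (6.3), each has probability at most $a_i^{-160}$ if $a_0$ is large.

We bound the probability of the forest by the geometric mean of these two products, and sum over all forests. This gives $\mathbb P(S\subset\mathcal C_j)\le p_j^{|S|}$, where
$$p_0=\sqrt{p'},\qquad p_{i+1}=9d_i^2p_i^2+2a_i^{-80}.$$
If $p'\le a_0^{-120}$, induction yields $p_i\le a_i^{-60}$. ∎

### 6.4. Proof of Theorem 6.1

Put $a=a_{j_*}$ and $\Psi=\Psi^{(j_*)}$, so that $\varphi^{-1/20}\le a\le\varphi^{-1/15}$. Let
$$\mathcal L=\log(1/\varphi),\qquad R=\big\lceil(\mathcal L/\varphi)^{1/2}\big\rceil.$$
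Choose $\mathfrak n\ge c|\mathbb T|/R^2$ square *boxes* of side $R$ with mutual distances at least $R$.

A box is *crowded* if it contains at least $\mathcal L$ faces of $\mathcal C_{j_*}$ with mutual distances larger than $a$. By Lemma 6.4, any $r$ given boxes are all crowded with probability at most
$$(R^2a^{-60})^{\lceil\mathcal L\rceil r}\le e^{-\mathcal L^2r}.$$
A box is *noisy* if it meets a rough square of side $\lceil a\rceil$. By (6.3) and independence, the same bound holds for noisy boxes.

Consider a box $\mathcal B$ that is not crowded. Its charged faces lie within distance $a$ of a set $P$ of at most $\mathcal L$ points. Define
$$\Theta(y)=\Big(\min\Big\{\mathcal L\log\frac{{\rm dist}(y,P)}{a^2},\ \frac{10\mathcal L^2}R\,{\rm dist}(y,\mathcal B^{\rm c})\Big\}\Big)_+$$
and, for $1\le i\le\mathcal L^2/15$,
$$g_i^0=\min\{(\Theta\circ\Psi-3i)_+,1\}.$$
The Lipschitz constant of $\Theta$ is $o(1/a)$ as $\varphi\to0$. Hence $g_i^0$ vanishes outside $\mathcal B$ and on all charged faces. It is constant on every hole. The supports of the ${\rm curl}\,g_i^0$ are disjoint.

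We have $\Theta\ge\mathcal L^2/4$ at all points with distance at least $a^2\varphi^{-1/4}$ from $P$ and at least $R/40$ from $\mathcal B^{\rm c}$. Since $\mathcal La^4\varphi^{-1/2}=o(R^2)$, it follows that $g_i^0=1$ on at least half of the box. So $g_i=t_ig_i^0$ is a cancelling function for some $t_i\le4\pi/\mathcal L$.

We verify (6.4) for $g_i$. Split the layer $\{3i-1<\Theta<3i+2\}$ according to which term attains the minimum. Put $r_i=a^2e^{3i/\mathcal L}$.

- The first part lies in at most $\mathcal L$ annuli, each of area at most $Cr_i^2/\mathcal L$. There $|\nabla\Theta|\le C\mathcal L/r_i$.
- The second part lies in a frame of area at most $CR^2/\mathcal L^2$. There $|\nabla\Theta|\le10\mathcal L^2/R$.

The annuli and the frame are much wider than $a$. The area bounds therefore survive a thickening by $Ca$. Cover the support of ${\rm curl}\,g_i$ by disjoint squares $Q$ of side $\lceil a\rceil$. Since $\Psi$ is $2$-Lipschitz and moves points by less than $a$, we obtain
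$$\gamma_Q\le C\max\{a^{-2},\mathcal L/R\},\qquad\sum_Q\gamma_Q^2a^2\le Ct_i^2\mathcal L^2\le C.$$
Thus, unless the box is noisy, every failure along a function $g_i$ is smooth.

Now make the attempts along all $g_i$ in all boxes that are not crowded. A single success sets $\psi=0$. By (II),
$$\mathcal I\le e^{M^2\varphi^2|\mathbb T|}\,\mathbb P(\text{no cancelling attempt succeeds}).$$
On the last event, each box is crowded, or noisy, or has $\lfloor\mathcal L^2/15\rfloor$ smooth failures. One of these three alternatives holds for at least $\mathfrak n/3$ boxes. By the bounds above and Lemma 6.3, the probability is at most $3\cdot2^{\mathfrak n}e^{-\mathcal L^2\mathfrak n/3}$.

Since $\mathfrak n\mathcal L^2\ge c|\mathbb T|\varphi\mathcal L$, the theorem follows for small $\varphi_0$. ∎

## 7. Finish of the proofs

### 7.1. Lower bound: proof of Theorem 2.1

Take $M$ and $p$ from Theorem 6.1, and choose $\lambda_0$ according to Proposition 5.1. Here $|\mathbb T|=(L/\ell)^d$ and $\varphi=B\ell^2$. For small $|B|$ and large $L$, (1.2) gives
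$$\beta\big(p_L(\mu,0)-p_L(\mu,B)\big)\ge c\,\ell^{2-d}|B|\log\frac1{|B|\ell^2}-C'B^2.$$
Since $\ell^2\asymp1/\mu$, the assertion follows for sufficiently small $B_0$. ∎

### 7.2. Upper bound: proof of Theorem 2.2

Place vortices on a square lattice of spacing $b=\sqrt{2\pi/|B|}$ in the $(x_1,x_2)$-plane. If $d=3$, they are vertical lines. Let $r(x)$ be the distance to the nearest vortex. The *core region* $O=\{r<1\}$ has volume $\frac12|B|L^d$.

Let $\mathcal J$ be the rotated gradient of the periodic Green function of this lattice, normalised so that
$${\rm curl}\,\mathcal J=2\pi\,{\rm sgn}(B)\sum_{\rm vortices}\delta-B.$$
After adding a constant vector of length $O(1/L)$ to $\mathcal J$, there is a unit section $s$ off the vortices with $\nabla_Bs=i\mathcal Js$. By scaling, $|\mathcal J|\le1/r+C/b$.

Put $\eta_1=\sin(\frac\pi2\min\{r,1\})$ and $\eta_2=\cos(\frac\pi2\min\{r,1\})$. The function
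$$\mathcal W=|\nabla\eta_1|^2+|\nabla\eta_2|^2+\eta_1^2|\mathcal J|^2$$
has spatial average at most
$$\frac{2\pi\log b+C}{b^2}\le\tfrac12|B|\log(1/|B|)+C|B|.$$

Let $\Gamma$ be the Gibbs state at rest. Apply the second quantisation of the isometry $\psi\mapsto(s\eta_1\psi,\eta_2\psi)$. The target Fock space is a tensor product. Call the two marginals $\Gamma_1$ and $\Gamma_2$; the second satisfies Dirichlet conditions on $O$. We compare them with $\Gamma$.

- By subadditivity, the entropies satisfy $S(\Gamma)\le S(\Gamma_1)+S(\Gamma_2)$.
- The interaction energy of $\Gamma_1$ is at most that of $\Gamma$, because $v\ge0$ and $\eta_1\le1$.
- The kinetic energies of $\Gamma_1$ and $\Gamma_2$ add up to that of $\Gamma$ plus $\rho_L(\mu)\int\mathcal W$. The term linear in $\mathcal J$ vanishes because $\Gamma$ has a real kernel.

Let $T_2$ be the kinetic energy of $\Gamma_2$, and let $N_2\le\rho_L(\mu)|O|$ be its mean particle number. Using $\Gamma_1$ in the Gibbs variational principle gives
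$$L^d\big(p_L(\mu,0)-p_L(\mu,B)\big)\le\rho_L(\mu)\int\mathcal W+(|\mu|+1)N_2-\big(T_2+N_2-S(\Gamma_2)/\beta\big).$$
The last bracket is at least the grand potential of the ideal gas in $O$ at chemical potential $-1$. The Dirichlet heat trace on $O$ is at most $C|O|(1+t^{-d/2})$, so this grand potential is at least $-C|O|$. This proves the theorem. ∎

### 7.3. Proofs of the corollaries

*Corollary 2.3.* Take $\varepsilon=1$. By Lemma 4.1(2), $\rho_L(3\lambda\rho_*)\le C\rho_*$. By Lemma 4.1(1) with constant $f$, $\rho_L(1/\beta)\ge1/(2\beta\lambda)$. By convexity, for every $\rho$ in the stated range, the supremum in ${\rm f}(\rho,0)=\sup_\mu(\mu\rho-p(\mu,0))$ is attained at some $\mu$ satisfying (2.1).

Since ${\rm Tr}_+e^{-\beta H_N^B}\le e^{-\beta\mu N}Z_L(\mu,B)$, we have
$${\rm f}(\rho,B)-{\rm f}(\rho,0)\ge p(\mu,0)-p(\mu,B).$$
Now apply Theorem 2.1. ∎

*Corollary 2.4.* We must show that $p(\mu,0)-p(\mu,B)+\frac12B^2>BH$ for all $B\ne0$. For $|B|\le B_0$ and small $|H|$, this follows from Theorem 2.1. For $|B|>B_0$ and $|H|\le B_0/2$, it follows from $p(\mu,B)\le p(\mu,0)$. ∎

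## References

[ACK11] S. Adams, A. Collevecchio and W. König, A variational formula for the free energy of an interacting many-particle system, *Ann. Probab.* **39**, 683–728 (2011).

[BOS26] M. Brooks, J. Oldenburg and D. Saint Aubin, Upper bound for the free energy of the dilute Bose gas around the critical temperature, arXiv:2612.40757.

[CY08] M. Correggi and J. Yngvason, Energy and vorticity in fast rotating Bose–Einstein condensates, *J. Phys. A* **41**, 445002 (2008).

[DEG26] P. Dario, D. van Engelenburg and C. Garban, The impact of disorder and non-convex interactions on delocalisation of height functions, arXiv:2604.24743.

[DRS12] B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, *J. Comput. Syst. Sci.* **78**, 731–764 (2012).

[ES88] R. G. Edwards and A. D. Sokal, Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm, *Phys. Rev. D* **38**, 2009–2012 (1988).

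[Fe53] R. P. Feynman, Atomic theory of the λ transition in helium, *Phys. Rev.* **91**, 1291–1301 (1953).

[Fe55] R. P. Feynman, Application of quantum mechanics to liquid helium, *Prog. Low Temp. Phys.* **1**, 17–53 (1955).

[FS81] J. Fröhlich and T. Spencer, The Kosterlitz–Thouless transition in two-dimensional Abelian spin systems and the Coulomb gas, *Commun. Math. Phys.* **81**, 527–602 (1981).

[FV77] M. Fannes and A. Verbeure, Correlation inequalities and equilibrium states, *Commun. Math. Phys.* **55**, 125–131 (1977).

[G70] J. Ginibre, Some applications of functional integration in statistical mechanics, in: *Statistical Mechanics and Quantum Field Theory* (Les Houches 1970), Gordon and Breach.

[K26] W. König, The free energy of the interacting Bose gas: a variational description with loops and interlacements, arXiv:2604.14318.

[Le11] M. Lewin, Geometric methods for nonlinear many-body quantum systems, *J. Funct. Anal.* **260**, 3535–3595 (2011).

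[LS06] E. H. Lieb and R. Seiringer, Derivation of the Gross–Pitaevskii equation for rotating Bose gases, *Commun. Math. Phys.* **264**, 505–537 (2006).

[LSY02] E. H. Lieb, R. Seiringer and J. Yngvason, Superfluidity in dilute trapped Bose gases, *Phys. Rev. B* **66**, 134529 (2002).

[OAI26] OpenAI, Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas, preprint, github.com/openai/math (2026).

[On49] L. Onsager, Statistical hydrodynamics, *Nuovo Cimento Suppl.* **6**, 279–287 (1949).

[PRS01] N. Prokof'ev, O. Ruebenacker and B. Svistunov, Critical point of a weakly interacting two-dimensional Bose gas, *Phys. Rev. Lett.* **87**, 270402 (2001).

[Ru69] D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin (1969).

[Sc55] M. R. Schafroth, Superconductivity of a charged ideal Bose gas, *Phys. Rev.* **100**, 463–475 (1955).

[SS07] E. Sandier and S. Serfaty, *Vortices in the Magnetic Ginzburg–Landau Model*, Birkhäuser (2007).

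[Sü24] A. Sütő, Infinite cycles of interacting bosons, arXiv:2409.19695.
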